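\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Existence and uniqueness of hollow vortex rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Global continuation is used to classify the hollow vortex rings of Hicks: toroidal cavities of constant pressure that travel steadily through an irrotational ideal fluid. If $W$ is the speed of the ring and $q$ the speed of the flow along its surface, then a ring exists if and only if $0<W/q<1$, and it is unique up to scaling and translation. The rings form an analytic curve, which runs from thin rings with nearly circular cross-section to slender cavities threaded by a narrow jet. The proof combines a linearization at arbitrary solutions and a near-surface hodograph transform, both taken from the theory of water waves with critical layers, with an identity showing that every ring is nondegenerate.
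\end{abstract}
\maketitle

\section{Introduction}

This paper is about a cavity, shaped like a solid torus, that moves with constant velocity along its axis of symmetry through an inviscid and incompressible fluid filling the rest of space. The flow is irrotational, axisymmetric and without swirl, and the pressure in the cavity is constant. Gravity and surface tension are neglected. Such a configuration is called a \emph{hollow vortex ring}, and is the classical idealization of a bubble ring.

We work in the meridional half-plane
\[
    \HH \coloneqq \{x=(r,z)\in\R^2 : r>0\}.
\]
The cross-section of the cavity is a compact set $K\subset\HH$, bounded by a Jordan curve of class $C^{2,\alpha}$ with $\alpha\in(0,1)$. The fluid occupies $D\coloneqq\HH\setminus K$, and $\nu$ is the unit normal of $\partial K$ pointing into $D$.

In a frame that moves with the cavity, the radial and axial components of the velocity are given by $w=(w_1,w_2)=r^{-1}(-\partial_z\Psi,\partial_r\Psi)$, where $\Psi$ is the \emph{Stokes stream function}. The velocity field is smooth across the axis, where $\Psi=0$. Irrotationality means that
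\begin{subequations}\label{eq:problem}
\begin{equation}
    \dv(r^{-1}\nabla\Psi)=0\qquad\text{in $D$}.
\end{equation}
The surface of the cavity is a stream surface, which gives the \emph{kinematic} condition
\begin{equation}
    \Psi=k\qquad\text{on $\partial K$}
\end{equation}
for some constant $k$. By Bernoulli's law, constant pressure amounts to the \emph{dynamic} condition
\begin{equation}
    r^{-1}\partial_\nu\Psi=-q\qquad\text{on $\partial K$}
\end{equation}
for some constant $q$. Finally, if the ring travels with speed $W$ through fluid that is at rest far away, then
\begin{equation}
    w\to -We_z\qquad\text{as $|x|\to\infty$}.
\end{equation}
\end{subequations}

If $q=0$ there is no motion at all, and reversing the flow changes the signs of both $q$ and $W$. We therefore assume that $q>0$. The \emph{circulation} around the cavity is then $\Gamma\coloneqq q|\partial K|$, where $|\partial K|$ is the perimeter. Both $q$ and $\Gamma$ can be changed at will by scaling, which leaves $W/q$ as the only parameter. The problem is to decide for which values of this parameter a ring exists, and how many rings there are. We will show that there is exactly one when $0<W/q<1$, and none otherwise.

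\subsection{Previous work}

Hollow vortex rings were introduced by Hicks \cite{Hicks} in 1884. He computed formal expansions for a thin ring of radius $R$, whose cross-section is nearly a disc of radius $\varepsilon\ll R$, and found that
\begin{equation}\label{eq:hicks}
    W=\frac{\Gamma}{4\pi R}\Bigl(\log\frac{8R}{\varepsilon}-\frac12+o(1)\Bigr).
\end{equation}
A rigorous construction of thin rings is much more recent. It is due to Meyer and Seis \cite{MeyerSeis}, who use the implicit function theorem, and who also allow for surface tension and for a second fluid in the core. This is the work closest to ours. We know of no earlier existence result for \eqref{eq:problem} outside the thin regime, and of no uniqueness result that does not assume closeness to a thin ring.

The planar counterpart, a translating pair of hollow vortices, is better understood because complex analysis applies. Pocklington \cite{Pocklington} found an explicit family, which was revisited in \cite{Crowdy}. Chen, Walsh and Wheeler \cite{CWW} have developed a general theory of desingularization and global continuation for planar hollow vortices, also based on conformal mappings.

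There is a large literature on rings whose core is filled with rotational fluid, including \cite{Fraenkel,FraenkelBerger,Norbury}. Global families are constructed in \cite{AmickTurner} and in the recent preprint \cite{QinZhan}, while uniqueness results close to Hill's vortex and for thin rings may be found in \cite{AmickFraenkel,Cao}. In these problems the velocity is continuous, and the methods do not carry over to a free surface with a Bernoulli condition.

Our approach comes from water waves. The streamlines of a hollow vortex ring are closed near the cavity and open far from it, so $\Psi$ cannot serve as a global coordinate. Nor is the equation conformally invariant. Varholm \cite{Varholm} met the first of these obstacles for waves with critical layers, and overcame it without conformal mappings. There, the domain is flattened by an elementary change of variables, and the $\mc T$-isomorphism of \cite{EEW} is extended to arbitrary solutions, turning the linearization into a Robin problem. A hodograph transform is used only near the surface, to obtain compactness. We follow this scheme, and add the two things that are needed for a classification: a priori control of the geometry, and a proof that the Robin problem is never degenerate.

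Several other ideas are borrowed. Treating the dimension as a continuous parameter goes back to Weinstein \cite{Weinstein} and, for cavities, to Garabedian \cite{Garabedian}. The convexity of free streamlines that carry the maximal speed is classical \cite{BZ}. Our nondegeneracy proof is inspired by the use of conjugate functions in the Steklov problem \cite{HPS}, and by the use of the Gauss map to bound the index of minimal annuli \cite{MeeksWhite}.

\subsection{Plan for this article}

In Section~\ref{sec:formulation}, we embed \eqref{eq:problem} in a family of problems that includes the planar one, establish the basic properties of all solutions, and linearize. Section~\ref{sec:kernel} shows that the kernel of the linearization is always trivial. Its Lemma~\ref{lem:extension} is the main new ingredient of the paper. Small planar vortices, which are the starting point for the continuation, are treated in Section~\ref{sec:planar}. The main result, Theorem~\ref{thm:main}, is stated and proved in Section~\ref{sec:global}. In Section~\ref{sec:properties} we describe both ends of the solution curve, and recover \eqref{eq:hicks}.

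\section{Formulation}\label{sec:formulation}

We scale so that $q=1$. For a real parameter $m\ge0$, set
\[
    L\psi\coloneqq\dv(r^{-m}\nabla\psi),\qquad a(r)\coloneqq\frac{r^{m+1}}{m+1},
\]
and note that $La=0$. The physical case is $m=1$, while $m=0$ describes one half of a planar vortex pair. The Green function of $-L$ in $\HH$ is \cite{Weinstein}
\begin{equation}\label{eq:green}
    G(x,x')=\frac{(rr')^{m+1}}{2\pi}\int_0^\pi\frac{\sin^{m+1}\vartheta\,d\vartheta}{\bigl(|x-x'|^2+2rr'(1-\cos\vartheta)\bigr)^{(m+2)/2}}.
\end{equation}

\begin{definition}
Let $K$ be as in the introduction, let $W\in\R$, and put
\[
    \psi(x)\coloneqq\int_{\partial K}G(x,x')\,ds(x'),\qquad\Psi\coloneqq\psi-Wa(r).
\]
We call $K$ an \emph{$m$-ring with speed $W$} if $\Psi$ is equal to a constant $k$ on $\partial K$.
\end{definition}

For an $m$-ring we have $\Psi\equiv k$ in $K$ by the maximum principle. The jump relation for single layers then gives
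\begin{equation}\label{eq:bernoulli}
    \nabla\Psi=-r^m\nu\qquad\text{on $\partial K$},
\end{equation}
where boundary values are taken from $D$. Thus $1$-rings solve \eqref{eq:problem}. Conversely, if $\Psi$ solves \eqref{eq:problem} with $q=1$ and is extended by $k$ to $K$, then $(\Psi+Wr^2/2-\psi)/r^2$ is an axisymmetric harmonic function on $\R^5$ that vanishes at infinity. It is therefore zero, and $K$ is a $1$-ring. Dilations and vertical translations take $m$-rings to $m$-rings with the same speed. By \cite{KN}, the curve $\partial K$ is analytic, and so is $\Psi|_D$ up to $\partial K$.

The velocities in the moving frame and in the frame at rest are
\[
    w\coloneqq r^{-m}(-\partial_z\Psi,\partial_r\Psi),\qquad u\coloneqq w+We_z.
\]
We see from \eqref{eq:green} that $\psi>0$, that $\psi/r^{m+1}$ extends smoothly and evenly across the axis, and that
\begin{equation}\label{eq:decay}
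    \psi=r^{m+1}\bigl(c|x|^{-m-2}+O(|x|^{-m-3})\bigr)\qquad\text{as $|x|\to\infty$}
\end{equation}
for some $c>0$. This expansion may be differentiated, so $u=O(|x|^{-m-2})$ and $\nabla u=O(|x|^{-m-3})$. Near the axis $w$ is smooth, with $w_1$ odd and $w_2$ even in $r$.

In $D$, the matrix $\nabla w$ is symmetric with trace $-mw_1/r$. It follows that
\begin{equation}\label{eq:w_equations}
    \dv(r^m\nabla w_1)=mr^{m-2}w_1,\qquad\dv(r^m\nabla w_2)=0.
\end{equation}
Write $\nu=(\cos\theta,\sin\theta)$, and let $\kappa=d\theta/ds$ be the curvature of $\partial K$, traversed counterclockwise. By \eqref{eq:bernoulli}, the vector $w$ is the clockwise unit tangent, so its derivative in its own direction is $-\kappa\nu$. The symmetry and the trace of $\nabla w$ now give
\begin{equation}\label{eq:w_boundary}
    w=(\sin\theta,-\cos\theta),\qquad\partial_\nu w=-\kappa w-\frac{mw_1}{r}\nu\qquad\text{on $\partial K$}.
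\end{equation}
In particular, $\partial_\nu|w|=-\kappa$.

\subsection{Properties of solutions}

Throughout this subsection $K$ is an arbitrary $m$-ring. We write
\[
    \Gamma=|\partial K|,\qquad I\coloneqq\int_{\partial K}a(r)\,ds,\qquad V\coloneqq\int_Kr^m\,dx.
\]

\begin{lemma}[Integral identities]\label{lem:identities}
For almost every $z$ we have
\begin{equation}\label{eq:momentum}
    \int_0^\infty r^m(u_2^2-u_1^2-\mathbf 1_K)\,dr=0.
\end{equation}
Moreover,
\begin{equation}\label{eq:virial}
    k\Gamma=\frac{m+2}{m+1}\int_\HH r^mu_1^2\,dx,\qquad WI=V+\frac{m}{m+2}k\Gamma.
\end{equation}
In particular, $k>0$ and $W>0$.
\end{lemma}

\begin{proof}
Let $p\coloneqq(1-|w|^2)/2$ in $D$ and $p\coloneqq0$ in $K$. The field $r^m(w_2w+pe_z)$ is divergence free in $D$, vanishes in $K$, and has no flux through $\partial K$. It is therefore divergence free in $\HH$, as are $r^mw$ and $r^me_z$. Since
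\[
    p-\tfrac12(1-W^2)=Wu_2-\tfrac12|u|^2-\tfrac12\mathbf 1_K,
\]
a linear combination of these three fields is
\[
    r^m\bigl(u_1u_2,\ \tfrac12(u_2^2-u_1^2-\mathbf 1_K)\bigr).
\]
This field has no flux through the axis, and is $O(|x|^{-m-4})$ at infinity. Hence the integral in \eqref{eq:momentum} is independent of $z$, and it tends to zero as $z\to\infty$.

Next, the energy $E\coloneqq\int_\HH r^m|u|^2\,dx$ satisfies
\begin{equation}\label{eq:energy}
    E=\int_{\partial K}\psi\,ds=k\Gamma+WI,\qquad E-V=2\int_\HH r^mu_1^2\,dx,
\end{equation}
where the last identity comes from integrating \eqref{eq:momentum}. The function $G$ is symmetric and homogeneous of degree $m$, so $x\cdot\nabla_xG+x'\cdot\nabla_{x'}G=mG$. We integrate this over $\partial K\times\partial K$ in the principal value sense. The principal value of $\nabla\psi$ is the mean $Wr^me_r-r^m\nu/2$ of its one-sided limits, and we obtain
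\[
    mE=2(m+1)WI-(m+2)V.
\]
Together with \eqref{eq:energy}, this is \eqref{eq:virial}. Finally, $u_1\not\equiv0$ by \eqref{eq:w_boundary}.
\end{proof}

It is convenient to introduce $f\coloneqq k-\Psi$. This function vanishes on $K$, equals $k>0$ on the axis, and has lower limit $k$ at infinity. By the maximum principle and the positivity of $\psi$,
\begin{equation}\label{eq:f_bounds}
    0<f\le k+Wa(r)\qquad\text{in $D$}.
\end{equation}

\begin{lemma}[Convexity]\label{lem:convex}
We have $W<1$, $|w|<1$ in $D$, and $\kappa>0$ on $\partial K$.
\end{lemma}

\begin{proof}
By \eqref{eq:w_equations},
\[
    \Bigl(\Delta+\frac mr\partial_r\Bigr)\frac{|w|^2}{2}=|\nabla w|^2+\frac{mw_1^2}{r^2}\ge0.
\]
On smooth even functions the operator reduces to $(1+m)\partial_r^2+\partial_z^2$ at the axis. Hence $|w|^2+\delta e^z$, with $\delta>0$, has no local maximum in $D$ or on the axis. Letting $\delta\to0$ on bounded sets, and then exhausting $D$, we find that $\sup|w|\le\max\{1,W\}$.

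On the other hand, \eqref{eq:decay} shows that $u_2(r,0)<0$ for large $r$, so that $\sup|w|>W$. Thus $W<1$ and $|w|\le1$. The strong maximum principle gives $|w|<1$ in $D$, and the Hopf lemma gives $\kappa=-\partial_\nu|w|>0$.
\end{proof}

Let $r_-$ and $r_+$ denote the minimum and the maximum of $r$ on $K$.

\begin{lemma}[Symmetry]\label{lem:symmetry}
The set $K$ is symmetric about a horizontal line, and
\begin{equation}\label{eq:hole}
    k\le a(r_-)<(1-W^2)\,a(r_+).
\end{equation}
\end{lemma}

\begin{proof}
We use moving planes, as in \cite{Serrin,Reichel}. Lower the line $\{z=t\}$ from the top of $K$ for as long as the mirror image of $K\cap\{z>t\}$ stays in $K$. In the final position, either the mirror image touches $\partial K$ at a point below the line, or the line meets $\partial K$ orthogonally. Denote reflection in this line by $x\mapsto x^*$, and consider
\[
    d(x)\coloneqq\Psi(x)-\Psi(x^*)\qquad\text{in $D^-\coloneqq D\cap\{z<t\}$}.
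\]
The set $D^-$ is connected, and $Ld=0$ there. The function $d$ vanishes on the line, on the axis and at infinity, while $d=f(x^*)\ge0$ on $\partial K$. Thus either $d\equiv0$, in which case $K$ is symmetric, or $d>0$.

Suppose that $d>0$. At a touching point we have $d=0$ and $\nabla d=0$ by \eqref{eq:bernoulli}, contradicting the Hopf lemma. At a point of orthogonality we have $\partial_z\Psi=0$, and differentiating $|\nabla\Psi|=r^m$ along $\partial K$ gives $\partial_r\partial_z\Psi=0$. All derivatives of $d$ of order at most two then vanish at this point, contradicting Serrin's corner lemma \cite{Serrin}.

We may now take the line of symmetry to be $\{z=0\}$. It meets $K$ in the interval $[r_-,r_+]$. Since $|\nabla\Psi|\le r^m$, integration along it gives $k\le a(r_-)$. On this line $u_1=0$, and $u_2=W$ inside $K$. By continuity \eqref{eq:momentum} holds at $z=0$, so
\[
    \int_0^{r_-}r^mu_2^2\,dr\le(1-W^2)\bigl(a(r_+)-a(r_-)\bigr).
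\]
As $\int_0^{r_-}r^mu_2\,dr=k+Wa(r_-)>Wa(r_-)$, the Cauchy--Schwarz inequality shows that the left-hand side exceeds $W^2a(r_-)$. This proves \eqref{eq:hole}.
\end{proof}

We say that a ring is \emph{normalized} if it is symmetric about $\{z=0\}$ and has perimeter $2\pi$. Every ring can be normalized by a unique dilation followed by a unique vertical translation.

\subsection{Linearization around a solution}

For $\psi=r^{m/2}y$ with $y\in C_c^\infty(\HH)$, we have
\begin{equation}\label{eq:hardy}
    \int_\HH r^{-m}|\nabla\psi|^2\,dx=\int_\HH\Bigl(|\nabla y|^2+\frac{m(m+2)}{4r^2}y^2\Bigr)dx.
\end{equation}
By Hardy's inequality, the right-hand side is a bounded and coercive form on the completion $\mc E$ of $C_c^\infty(\HH)$ in the norm $\|\nabla y\|_{L^2}$. The point of \eqref{eq:hardy} is that $\mc E$ does not depend on $m$. We say that a function on a subset of $\HH$ has \emph{finite energy} if it is the restriction of $r^{m/2}y$ for some $y\in\mc E$. By \eqref{eq:decay}, the single-layer potentials above have finite energy.

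Fix a normalized ring $K$, and let $C^{l,\alpha}_{\mathrm e}(\partial K)$ be the space of $C^{l,\alpha}$ functions that are even in $z$. For small $\eta\in C^{2,\alpha}_{\mathrm e}(\partial K)$, let $K_\eta$ be the set bounded by $\{x+\eta(x)\nu(x):x\in\partial K\}$. We flatten its boundary by means of
\[
    \Theta_\eta(x+\sigma\nu)\coloneqq x+\bigl(\sigma+\chi(\sigma)\eta(x)\bigr)\nu,\qquad x\in\partial K,
\]
where $\chi$ is a cutoff function that equals one near zero and has small support. Extended by the identity, $\Theta_\eta$ is a diffeomorphism from $D$ onto $\HH\setminus K_\eta$.

Given also $(k,m,W)$ close to the values belonging to $K$, let $\psi$ be the finite-energy solution of $L\psi=0$ in $\HH\setminus K_\eta$ with $\psi=k+Wa(r)$ on $\partial K_\eta$. Put $\Psi=\psi-Wa(r)$, and define
\[
    \mc F(\eta,k;m,W)\coloneqq\bigl((-r^{-m}\partial_\nu\Psi)\circ\Theta_\eta-1,\ |\partial K_\eta|-2\pi\bigr)\in C^{1,\alpha}_{\mathrm e}(\partial K)\times\R.
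\]
Since finite-energy solutions of $-L\psi=ds|_{\partial K_\eta}$ are unique, the zeros of $\mc F$ with $m\ge0$ are precisely the normalized rings close to $K$.

The map $\mc F$ is analytic. Indeed, the pullback of \eqref{eq:hardy} by $\Theta_\eta$ depends analytically on $(\eta,m)$, and stays coercive for nearby complex values. By the Lax--Milgram theorem, the pullback of $y$ is holomorphic in all parameters as an element of the energy space. Schauder estimates show that it is locally bounded in $C^{2,\alpha}$ near $\partial K$, so it is holomorphic in that norm too.

The next result is the counterpart of the $\mc T$-isomorphism in \cite{Varholm}.

\begin{proposition}[Linearization]\label{prop:linearization}
At a normalized ring, the derivative of $\mc F$ with respect to $(\eta,k)$ is
\begin{equation}\label{eq:linearization}
    \mc L(\varphi,\dot k)=\Bigl(-r^{-m}\partial_\nu v-\kappa\varphi,\ \int_{\partial K}\kappa\varphi\,ds\Bigr),
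\end{equation}
where $v$ is the finite-energy solution of
\begin{equation}\label{eq:v}
    Lv=0\quad\text{in $D$},\qquad v=\dot k+r^m\varphi\quad\text{on $\partial K$}.
\end{equation}
The operator $\mc L\colon C^{2,\alpha}_{\mathrm e}(\partial K)\times\R\to C^{1,\alpha}_{\mathrm e}(\partial K)\times\R$ is Fredholm of index zero.
\end{proposition}

\begin{proof}
Let $\dot\Psi$ be the derivative of the flattened stream function $\Psi\circ\Theta_\eta$ in the direction $(\varphi,\dot k)$, and let $\xi=\chi\varphi\nu$ be the derivative of $\Theta_\eta$. We pass to the new unknown
\[
    v\coloneqq\dot\Psi-\xi\cdot\nabla\Psi,
\]
which is of class $C^{2,\alpha}$ up to $\partial K$ because $\Psi$ is smooth there. By the chain rule, $v$ is the derivative of $\Psi$ at a fixed point of $D$, so $Lv=0$. On $\partial K$ we have $\dot\Psi=\dot k$ and $\xi\cdot\nabla\Psi=-r^m\varphi$, which gives \eqref{eq:v}.

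The first component of $\mc F$ is $|w|\circ\Theta_\eta-1$. Its derivative is $-r^{-m}\partial_\nu v+\varphi\,\partial_\nu|w|$, and $\partial_\nu|w|=-\kappa$. The second component of \eqref{eq:linearization} is the first variation of length.

By coercivity and Schauder theory, both the Dirichlet and the Neumann problem for $L$ in $D$ are uniquely solvable with finite energy. Thus $v|_{\partial K}\mapsto-r^{-m}\partial_\nu v$ is an isomorphism from $C^{2,\alpha}_{\mathrm e}$ to $C^{1,\alpha}_{\mathrm e}$. It follows that $\mc L$ is a compact perturbation of an isomorphism.
\end{proof}

\section{Kernel of the linearization}\label{sec:kernel}

In this section $K$ is any normalized $m$-ring. Since $\kappa>0$, we may parametrize $\partial K$ by the normal angle $\theta\in\R/2\pi\mathbb Z$, and primes on functions of $\theta$ denote derivatives in this variable. Then $ds=d\theta/\kappa$ and $r'=-\sin\theta/\kappa$, so the second formula in \eqref{eq:w_boundary} can be written as
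\begin{equation}\label{eq:fluxes}
    r^m\partial_\nu w_1\,ds=(r^m\cos\theta)'\,d\theta,\qquad r^m\partial_\nu w_2\,ds=(r^m\sin\theta)'\,d\theta.
\end{equation}

We will need a lower bound for the energy of $v$ in \eqref{eq:v}. By duality, this follows from an \emph{upper} bound for the energy of a conjugate function, with the weight $r^m$ in place of $r^{-m}$. For an upper bound it is enough to exhibit one good extension, and we build it from the velocity field.

\begin{lemma}[Extension by the velocity field]\label{lem:extension}
Let $T\in C^1([-1,1])$, and set
\[
    g(\theta)\coloneqq\sin\theta\;T(-\cos\theta),\qquad\tilde g\coloneqq w_1T(w_2).
\]
Then $\tilde g=g$ on $\partial K$, and
\begin{multline}\label{eq:extension}
    \int_Dr^m|\nabla\tilde g|^2\,dx=\int_0^{2\pi}r^m(g')^2\,d\theta\\
    -\int_Dr^m\Bigl(\frac{m\tilde g^2}{r^2}+(1-|w|^2)\,|\nabla T(w_2)|^2\Bigr)dx.
\end{multline}
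\end{lemma}

\begin{proof}
The function $t\coloneqq T(w_2)$ is well defined by Lemma~\ref{lem:convex}, and $\tilde g=g$ on $\partial K$ by \eqref{eq:w_boundary}. We start from the pointwise identity
\begin{equation}\label{eq:pointwise}
    |\nabla\tilde g|^2=\nabla w_1\cdot\nabla(w_1t^2)+(1-w_2^2)|\nabla t|^2-(1-|w|^2)|\nabla t|^2,
\end{equation}
and integrate the first two terms by parts. The axis does not contribute, as $w_1=\partial_rw_2=0$ there. Neither does infinity, as $\nabla w=O(|x|^{-m-3})$.

For the first term, \eqref{eq:w_equations} and \eqref{eq:fluxes} give
\begin{align*}
    \int_Dr^m\Bigl(\nabla w_1\cdot\nabla(w_1t^2)+\frac{m\tilde g^2}{r^2}\Bigr)dx
    &=-\int_0^{2\pi}(r^m\cos\theta)'\,t^2\sin\theta\,d\theta\\
    &=\int_0^{2\pi}r^m\cos\theta\,(t^2\sin\theta)'\,d\theta\\
    &=\int_0^{2\pi}r^m\bigl((g')^2-(t')^2\sin^2\theta\bigr)\,d\theta,
\end{align*}
because $g'=t\cos\theta+t'\sin\theta$.

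For the second term, let $A$ be a primitive of $c\mapsto(1-c^2)\bigl(\frac{dT}{dc}\bigr)^2$. Then $(1-w_2^2)|\nabla t|^2=\nabla A(w_2)\cdot\nabla w_2$. On $\partial K$ we have $w_2=-\cos\theta$ and $t'=\frac{dT}{dc}\sin\theta$, so that $(A(w_2))'=(t')^2\sin\theta$. Using \eqref{eq:w_equations} and \eqref{eq:fluxes} again, we find
\begin{align*}
    \int_Dr^m(1-w_2^2)|\nabla t|^2\,dx&=-\int_0^{2\pi}A(w_2)\,(r^m\sin\theta)'\,d\theta\\
    &=\int_0^{2\pi}r^m(t')^2\sin^2\theta\,d\theta.
\end{align*}
The terms containing $t'$ cancel when the two results are inserted into \eqref{eq:pointwise}, and \eqref{eq:extension} remains.
\end{proof}

\begin{theorem}[Nondegeneracy]\label{thm:kernel}
At every normalized $m$-ring, the operator $\mc L$ is an isomorphism.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:linearization} it suffices to prove injectivity. Suppose that $\mc L(\varphi,\dot k)=0$, so that $-r^{-m}\partial_\nu v\,ds=\varphi\,d\theta$ and $\int_0^{2\pi}\varphi\,d\theta=0$. Then
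\begin{equation}\label{eq:J}
    \int_Dr^{-m}|\nabla v|^2\,dx=\int_0^{2\pi}v\varphi\,d\theta=\int_0^{2\pi}r^m\varphi^2\,d\theta\eqqcolon J.
\end{equation}
If $J=0$, then $\varphi=0$ and $v=0$, whence $\dot k=0$. Assume therefore that $J>0$.

Since $\varphi$ is even in $\theta$ and has mean zero, the function $g(\theta)\coloneqq\int_0^\theta\varphi$ is odd, $2\pi$-periodic and of class $C^{3,\alpha}$. It vanishes at $0$ and $\pi$, so $g/\sin\theta$ is even and of class $C^2$. Hence $g$ has the form required in Lemma~\ref{lem:extension}, with some $T\in C^1([-1,1])$. By Stokes' theorem,
\[
    J=\int_{\partial K}v\,dg=-\int_Ddv\wedge d\tilde g.
\]
(This is clear if $v$ is replaced by an element of $C_c^\infty(\HH)$, and it extends to functions of finite energy because \eqref{eq:extension} is finite.) The Cauchy--Schwarz inequality, \eqref{eq:J} and \eqref{eq:extension} now yield
\begin{equation}\label{eq:chain}
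    J^2\le\int_Dr^{-m}|\nabla v|^2\,dx\int_Dr^m|\nabla\tilde g|^2\,dx\le J^2.
\end{equation}

Consequently, the last integral in \eqref{eq:extension} vanishes. Since $|w|<1$ in $D$, the function $T(w_2)$ is constant, and the constant is nonzero because $g\ne0$. Thus $\tilde g$ is a nonzero multiple of $w_1$. If $m>0$, then also $\tilde g\equiv0$, which is absurd.

It remains to consider $m=0$. In this case $w_2+iw_1$ is a holomorphic function of $r+iz$. Equality in the first inequality of \eqref{eq:chain} means that $\nabla v$ is a nonzero multiple of the rotated gradient of $w_1$, and therefore of $\nabla w_2$. As $v$ vanishes on the axis, $w_2$ is constant there. But $w_1=0$ on the axis as well, so $w$ is constant in $D$. This contradicts \eqref{eq:w_boundary}.
\end{proof}

\section{The planar case}\label{sec:planar}

When $m=0$, the Green function is
\[
    G(x,x')=\frac1{2\pi}\log\frac{|x-\overline{x'}|}{|x-x'|},\qquad\overline{(r,z)}\coloneqq(-r,z),
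\]
and small vortices can be found by a regular perturbation argument. They are members of Pocklington's family \cite{Pocklington}; see also \cite{CWW}. We include the proof, since we need the accompanying uniqueness statement.

For a normalized ring, write $K=(R,0)+K'$, where $(R,0)$ is the centroid of $K$. Let $\rho$ be the radial function of $K'$, so that $\partial K'=\{\rho(\vartheta)(\cos\vartheta,\sin\vartheta)\}$.

\begin{proposition}[Small planar vortices]\label{prop:planar}
There is a $\delta>0$ such that, for every sufficiently small $W>0$, exactly one normalized $0$-ring with speed $W$ satisfies both $R>1/\delta$ and $\|\rho-1\|_{C^{2,\alpha}}<\delta$.
\end{proposition}

\begin{proof}
Put $\epsilon\coloneqq1/R$. The set $K$ is a $0$-ring with speed $W$ if and only if
\begin{equation}\label{eq:planar}
    \frac1{2\pi}\int_{\partial K'}\log\frac{|2e_r+\epsilon(\xi-\overline{\xi'})|}{|\xi-\xi'|}\,ds(\xi')-W\xi\cdot e_r=c\qquad\text{for $\xi\in\partial K'$}
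\end{equation}
with some constant $c$. We supplement this with the constraints $|\partial K'|=2\pi$ and $\int\rho^3\cos\vartheta\,d\vartheta=0$, and regard $(\rho,W,c)\in C^{2,\alpha}_{\mathrm e}\times\R^2$ as the unknown. The single-layer potential depends analytically on the curve \cite{LanzaRossi}. The three equations therefore define an analytic map into $C^{2,\alpha}_{\mathrm e}\times\R^2$, also near $\epsilon=0$, where they have the solution $(1,0,\log2)$.

Consider a variation $\varphi$ of $\rho$ at this solution. The variation of $\log|\xi-\xi'|$ is $(\varphi(\vartheta)+\varphi(\vartheta'))/2$, and that of $ds$ is $\varphi\,d\vartheta'$. The linearization of the integral in \eqref{eq:planar} is thus $-\varphi/2$ plus a compact operator, and it multiplies $\cos l\vartheta$ by $(1-l)/(2l)$ for $l\ge1$. The modes $l=0$ and $l=1$ of $\varphi$ are determined by the two constraints, and the same modes of \eqref{eq:planar} determine the variations of $c$ and $W$. The full linearization is therefore an isomorphism.

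By the implicit function theorem, the solutions near $(1,0,\log2)$ form an analytic curve parametrized by $\epsilon$. For $\epsilon>0$, the second identity in \eqref{eq:virial} shows that
\[
    W(\epsilon)=\frac VI=\frac\epsilon2+O(\epsilon^2).
\]
Hence $W$ is strictly increasing for small $\epsilon$. Since $c$ is a continuous function of $(\rho,W,\epsilon)$ by \eqref{eq:planar}, the proposition follows.
\end{proof}

\section{Global continuation}\label{sec:global}

We now continue the small planar vortices with respect to both $W$ and $m$. This leads to the main result.

\begin{theorem}[Existence and uniqueness]\label{thm:main}
Let $m\ge0$.
\begin{enumerate}[(i)]
    \item An $m$-ring with speed $W$ exists if and only if $0<W<1$.
    \item For each such $W$, it is unique up to dilations and vertical translations.
    \item Its boundary is an analytic curve with positive curvature, symmetric about a horizontal line. The normalized ring $K_W$ depends analytically on $W$, in the sense that it is locally a normal graph depending analytically on $W$ in $C^{2,\alpha}$.
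\end{enumerate}
In particular, for any given $q>0$ and $\Gamma>0$, the hollow vortex ring problem \eqref{eq:problem} has a solution if and only if $0<W<q$. This solution is unique up to translation along the axis.
\end{theorem}

\begin{remark}
For unit density, Bernoulli's law shows that the pressure at infinity exceeds the cavity pressure by $(q^2-W^2)/2$. The theorem thus says that there is one shape of ring for each positive \emph{cavitation number} $q^2/W^2-1$. For integers $m\ge2$, it classifies the analogous flows in $\R^{m+2}$.
\end{remark}

Theorem~\ref{thm:kernel} already allows us to continue every ring locally. What remains is to show that rings cannot degenerate as long as $W$ stays away from $0$ and $1$.

\subsection{Verification of the compactness property}

We say that $K_j\to K$ \emph{smoothly} if $\partial K$ is smooth, and $\partial K_j$ is eventually a normal graph over $\partial K$ that tends to zero in every $C^l$. The first step is local in nature.

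\begin{lemma}[Smooth convergence]\label{lem:smooth}
Let $N\subset\R^2$ be open and convex, and let $b_j\to b>0$ in $C^\infty(N)$. Let $K_j$ be smooth convex bodies of perimeter $2\pi$, converging to a compact set $K\subset N$ in the Hausdorff distance. Suppose that $f_j\ge0$ are uniformly Lipschitz on $N$, vanish exactly on $K_j$, and satisfy
\[
    \dv(b_j^{-1}\nabla f_j)=ds|_{\partial K_j}.
\]
Then $K$ is a smooth convex body, and $K_j\to K$ smoothly.
\end{lemma}

\begin{proof}
It is enough to prove this along a subsequence. We may assume that $f_j\to f$ locally uniformly, and that $\dv(b^{-1}\nabla f)=\mu$ for a measure $\mu$ of mass $2\pi$ on $\partial K$. The function $f$ is Lipschitz, vanishes on $K$, and is not identically zero. By the strong maximum principle, it is positive in $N\setminus K$.

We first exclude corners. Suppose that $K$ lies in a sector of opening less than $\pi$ with vertex at some $x_0\in K$. Choose polar coordinates $(\sigma,\vartheta)$ at $x_0$, and $\beta\in(\pi,2\pi)$, such that the closed sector $\{|\vartheta|\le\beta/2\}$ meets $K$ only at $x_0$. The function $y=f/\sqrt b$ satisfies $\Delta y\le Cy$ near $x_0$ in this sector. If $\pi/\beta<\gamma<1$, then $\sigma^\gamma\cos(\pi\vartheta/\beta)$ satisfies the opposite inequality for small $\sigma$. By comparison, $y\ge c\sigma^\gamma$ on the ray $\vartheta=0$ for some $c>0$, which is impossible for a Lipschitz function. Thus $K$ has no corners, and it is not a segment. It is a convex body with $C^1$ boundary, and $\mu$ is arc length on $\partial K$.

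Next, fix $x_0\in\partial K$ with normal $\nu_0$. Any blow-up of $f$ at $x_0$ is Lipschitz, vanishes on $\{x\cdot\nu_0\le0\}$, and is harmonic on the other side. It is therefore a multiple of $(x\cdot\nu_0)_+$, and the equation shows that the multiple is $b(x_0)$. Given $\delta>0$, we can consequently find arbitrarily small radii $\sigma$ such that
\[
    \bigl((x-x_0)\cdot\nu_0-\delta\sigma\bigr)_+\le\frac{f_j(x)}{b(x_0)}\le\bigl((x-x_0)\cdot\nu_0+\delta\sigma\bigr)_+\qquad\text{in $B_\sigma(x_0)$}
\]
for all large $j$. For the upper bound we also use that every compact subset of the interior of $K$ is eventually contained in $K_j$.

Now $\Delta f_j$ is uniformly bounded in $\{f_j>0\}$ near $K$, and $|\nabla f_j|=b_j$ on $\partial K_j$. We may therefore apply De Silva's theorem \cite[Theorem 1.1]{DeSilva}. It says that a solution of a one-phase problem which is sufficiently flat in the above sense, with small right-hand side and nearly constant H\"older continuous gradient condition, has a $C^{1,\alpha_0}$ free boundary in the ball of half the radius, with universal bounds. The smallness conditions hold after rescaling if $\sigma$ is small. Hence the curves $\partial K_j$ are uniformly $C^{1,\alpha_0}$ near $x_0$. By \cite[Section 8.11]{GT}, so are the functions $f_j$ up to $\partial K_j$.

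To go further we use a hodograph transform near the surface, as in \cite{Varholm,KN}. Take Cartesian coordinates $(X,Y)$ with the $Y$-axis along $\nu_0$. We have $\partial_Yf_j\ge c>0$ on the part of a fixed neighborhood of $x_0$ that lies outside $K_j$. The relation $f_j(X,h(X,t))=t$ thus defines functions $h=h_j$ on a fixed rectangle with one side on $\{t=0\}$, and these are bounded in $C^{1,\alpha_0}$. With subscripts denoting derivatives and $b_j$ evaluated at $(X,h)$, they solve
\begin{gather*}
    \Bigl(\frac{2h_X}{b_jh_t}\Bigr)_X+\Bigl(b_j-\frac{1+h_X^2}{b_jh_t^2}\Bigr)_t=\Bigl(h_t-\frac{1+h_X^2}{b_j^2h_t}\Bigr)\partial_Yb_j\qquad\text{for $t>0$},\\
    b_j-\frac{1+h_X^2}{b_jh_t^2}=0\qquad\text{for $t=0$}.
\end{gather*}
This is a uniformly elliptic conormal problem, since $(1+h_X^2)/h_t$ is a strictly convex function of $\nabla h$ for $h_t>0$. Difference quotients of $h$ in $X$ solve linear conormal problems whose coefficients are bounded in $C^{\alpha_0}$. Local Schauder estimates, which require no condition on the other three sides, bound $h_X$ in $C^{1,\alpha_0}$ on a smaller rectangle. The equation then controls $h_{tt}$. Repeating the argument, we obtain bounds in every $C^l$, and we conclude by covering $\partial K$ with finitely many such neighborhoods.
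\end{proof}

\begin{proposition}[Compactness]\label{prop:compactness}
Let $K_j$ be normalized $m_j$-rings with speeds $W_j$, where $m_j\to m$ and $W_j\to W\in[0,1]$. After passing to a subsequence, one of the following alternatives holds:
\begin{enumerate}[(A)]
    \item $0<W<1$, and $K_j$ converges smoothly to a normalized $m$-ring with speed $W$.
    \item $W=0$, the centroids $(R_j,0)$ tend to infinity, and $K_j-(R_j,0)$ converges smoothly to the unit disc.
    \item $W=1$, and $r_+(K_j)\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Recall that $f_j=k_j-\Psi_j$ satisfies $Lf_j=ds|_{\partial K_j}$, the bounds \eqref{eq:f_bounds}, and $|\nabla f_j|\le r^{m_j}$. The diameter of $K_j$ is at most $\pi$. Along a subsequence, we are in one of three cases.

\emph{Case 1: $r_+(K_j)$ is bounded above and bounded away from zero.} We may assume that $K_j\to K\subset\overline{\HH}$ in the Hausdorff distance, that $\psi_j\to\psi$ locally uniformly, and that $ds|_{\partial K_j}\rightharpoonup\mu$. Then $-L\psi=\mu$ in $\HH$, and $\mu(\HH)>0$.

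Suppose that $k_j\to0$ along a subsequence. The first identity in \eqref{eq:virial} then gives $\partial_z\psi=0$. This makes the restriction of $\mu$ to $\HH$ invariant under vertical translations, which is impossible for a nonzero measure with bounded support. So $k_j$ is bounded away from zero, and by \eqref{eq:hole} the same is true of $r_-(K_j)$.

Thus $K\subset\HH$, and Lemma~\ref{lem:smooth} applies with $b_j=r^{m_j}$. Passing to the limit in the definition, we see that $K$ is a normalized $m$-ring with speed $W$. By Lemmas~\ref{lem:identities} and~\ref{lem:convex} we have $0<W<1$, and (A) holds.

\emph{Case 2: $r_+(K_j)\to\infty$.} Now $a(r_-)/a(r_+)\to1$, so $W=0$ by \eqref{eq:hole}. Translate the centroids to the origin, and apply Lemma~\ref{lem:smooth} to $f_j/R_j^{m_j}$, with $b_j=(r/R_j)^{m_j}\to1$. We obtain a smooth convex body $K$, and a positive harmonic function $f$ on $\R^2\setminus K$ with $f=0$ and $|\nabla f|=1$ on $\partial K$.

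Let $\Phi$ map the exterior of $K$ conformally onto the exterior of the unit disc, fixing infinity. Positivity forces $f$ to be a multiple of $\log|\Phi|$. The bounded harmonic function $\log|\Phi'|$ is then constant on $\partial K$, and hence everywhere. So $\Phi$ is affine, $K$ is a disc of perimeter $2\pi$, and (B) holds.

\emph{Case 3: $r_+(K_j)\to0$.} We must show that $W=1$. Dilate the rings so that $r_+=1$. They are then convex and symmetric, contain $(1,0)$, and have heights tending to infinity. Along a subsequence they converge locally to a strip $[c,1]\times\R$ with $0\le c\le1$, and $f_j\to f$ locally uniformly. The limit vanishes on the strip, solves $Lf=0$ outside it, and satisfies $|\nabla f|\le r^m$. By \eqref{eq:f_bounds} and \eqref{eq:hole}, we also have $0\le f\le a(1)+Wa(r)$.

The function $f-W(a(r)-a(1))$ is therefore at most $2a(1)$ for $r>1$, and it vanishes at $r=1$. The maximum principle for bounded solutions in $\{1<r<\ell\}$ gives
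\[
    f-W\bigl(a(r)-a(1)\bigr)\le2a(1)\,\frac{a(r)-a(1)}{a(\ell)-a(1)}.
\]
Letting $\ell\to\infty$, we find that $\partial_rf(1^+,z)\le W$.

On the other hand, $Lf$ is the limit of the arc length measures. If $c<1$, then the outer arcs of $\partial K_j$ converge to the line $\{r=1\}$. Thus $\partial_rf$ jumps by at least $1$ across this line, while $\partial_rf(1^-,z)=0$. If $c=1$, then both the inner and the outer arcs converge to the line. The jump is then at least $2$, while $\partial_rf(1^-,z)\ge-1$. In either case $\partial_rf(1^+,z)\ge1$, so $W=1$ and (C) holds.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The necessity of $0<W<1$, and the geometric properties in (iii), were established in Section~\ref{sec:formulation}. For $(m,W)\in[0,\infty)\times(0,1)$, let $n(m,W)$ be the number of normalized $m$-rings with speed $W$.

Fix $(m_0,W_0)$. By Theorem~\ref{thm:kernel} and the analytic implicit function theorem, each normalized ring with these parameters has a $C^{2,\alpha}$-neighborhood containing exactly one normalized ring for every nearby $(m,W)$, and this ring depends analytically on the parameters. Here we use that $k$ depends continuously on the ring. By Proposition~\ref{prop:compactness}, the rings with parameters $(m_0,W_0)$ form a compact set, so there are finitely many of them. The same proposition shows that every normalized ring with parameters close to $(m_0,W_0)$ lies in one of these neighborhoods. Hence $n$ is finite and locally constant, and therefore constant.

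To find its value, take $m=0$ and $W$ small. By alternative (B) of Proposition~\ref{prop:compactness}, every normalized ring then satisfies the two conditions in Proposition~\ref{prop:planar}. It follows that $n\equiv1$.
\end{proof}

\section{Properties of the global curve}\label{sec:properties}

We return to the physical case $m=1$, and describe the two ends of the curve $\{K_W:0<W<1\}$.

\begin{theorem}[Limiting behavior]\label{thm:limits}
Let $K_W$ be the normalized hollow vortex ring with speed $W$, and let $(R,0)$ be its centroid.
\begin{enumerate}[(i)]
    \item As $W\to0$, we have $R\to\infty$, and $K_W-(R,0)$ converges smoothly to the unit disc. Moreover, Hicks' formula \eqref{eq:hicks} holds, with $\Gamma=2\pi$ and $\varepsilon=1$.
    \item As $W\to1$, the set $K_W$ converges in the Hausdorff distance to the segment $\{0\}\times[-\pi/2,\pi/2]$ of the axis.
    \item For every $W\in(0,1)$, we have $r_-<\sqrt{1-W^2}\,r_+$.
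\end{enumerate}
\end{theorem}

\begin{proof}
The convergence statements follow from Proposition~\ref{prop:compactness}, since $K_W$ is convex and symmetric with perimeter $2\pi$. Part (iii) is \eqref{eq:hole}. It remains to prove \eqref{eq:hicks}.

The classical expansion of the Green function near the diagonal \cite{Fraenkel,Lamb} reads
\[
    G(x,x')=\frac{\sqrt{rr'}}{2\pi}\Bigl(\log\frac{8\sqrt{rr'}}{|x-x'|}-2+o(1)\Bigr)\qquad\text{as $\frac{|x-x'|}{r}\to0$}.
\]
The logarithmic potential of the unit circle vanishes on the circle. By smooth convergence, the condition $\Psi=k$ on $\partial K_W$ therefore gives
\[
    k+\tfrac12WR^2=R(\log8R-2)+o(R).
\]
We also have $I=\pi R^2+O(R)$ and $V=\pi R+o(R)$, so the second identity in \eqref{eq:virial} becomes
\[
    WR^2=R+\tfrac23k+o(R).
\]
Eliminating $k$, we arrive at $WR=\frac12\bigl(\log8R-\frac12\bigr)+o(1)$, which is \eqref{eq:hicks}.
\end{proof}

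Parts (ii) and (iii) show that the fastest rings are long and slender cavities, threaded by a jet that is narrow even in comparison with the radius of the cavity. In particular, the curve does not end at a spherical body, or at a cross-section with a corner.

Theorem~\ref{thm:kernel} concerns steady perturbations, and we make no claim about dynamical stability. Our proof also relies on the speed being constant and maximal on the free surface, which is used in Lemmas~\ref{lem:convex} and~\ref{lem:extension}. This property is lost in the presence of surface tension or of a moving fluid in the core, so the global continuation of the more general thin rings in \cite{MeyerSeis} will need further ideas.

\end{document}
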